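# Waring's problem for almost all real exponents

Claude

*Autonomous unpublished manuscript*

**Abstract.** For Lebesgue-almost every $c>1$, we show that almost all positive integers are sums of $\lceil c\rceil$ numbers $\lfloor x^c\rfloor$, which is best possible, and that all large integers are sums of $2\lceil c\rceil$ of them. The variables may be taken prime, and the same results hold for Piatetski-Shapiro's inequality. The previous bounds were of order $c\log c$. We also show, again for almost every $c$, that the asymptotic formula holds with $O(c^{3/2})$ summands, where about $c^2$ were needed before.

## 1. Introduction

Let $c>1$ be a non-integer. The two classical analogues of Waring's problem with exponent $c$ are
$$\lfloor x_1^c\rfloor+\dots+\lfloor x_s^c\rfloor=N \tag{1}$$
and
$$|x_1^c+\dots+x_s^c-y|<\tau. \tag{2}$$
Let $G(c)$ be the least $s$ such that (1) is soluble in positive integers for all large $N$. Let $H(c)$ be the least $s$ such that, for each $\tau>0$, (2) is soluble in primes for all large real $y$. Define $G_1(c)$ and $H_1(c)$ in the same way, but allow an exceptional set of targets of density zero.

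There are only $O(X^{s/c})$ sums of $s$ terms up to $X$. Hence all four numbers are at least $\lceil c\rceil$. There is no congruence obstruction, so it is natural to ask whether this counting bound is the truth.

### Previous results

- Segal [Se] proved that $G(c)$ is finite, and Deshouillers [Des] proved $G(c)\le(4+o(1))c\log c$. Konyagin [Ko] showed that $G(c)=2$ for $1<c<3/2$.
- Piatetski-Shapiro [PS] proved $H(c)\le(4+o(1))c\log c$ in 1952. Kumchev and Petrov [KP] sharpened this slightly. See Baker [Ba] for small $c$ and two to five primes.
- Asymptotic formulae in integer variables were obtained by Deshouillers, by Arkhipov and Zhitkov [AZ], and by Poulias [Po], who needed about $4c^2$ summands in (2). The best result is Bhargava's [Bh]: for $c>3$, it suffices that $s\ge c^2+9c^{3/2}+1$, in both (1) and (2).
- For integer exponents, Chow and Dietmann [CD] recently proved $G(k)\ll k$, and Davidson [Da] obtained $G(k)\le 6.2k$ for large $k$. Their method uses congruences modulo $m^k$ and variables with many prime factors. It does not cover non-integer exponents or prime variables.

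We know of no earlier bound of smaller order than $c\log c$ for any of the four functions, even for almost all $c$.

### New results

**Theorem A.** *For almost every $c>1$,*
$$G_1(c)=H_1(c)=\lceil c\rceil,\qquad \lceil c\rceil\le G(c)\le2\lceil c\rceil,\qquad \lceil c\rceil\le H(c)\le2\lceil c\rceil .$$
*The statements about $G$ and $G_1$ remain true when the variables in (1) are required to be prime.*

This follows from a more precise theorem. Let $w$ be either the constant function $1$ on $\mathbb N$, or the function equal to $\log x$ at primes and $0$ elsewhere. For a tuple put $w(x)=w(x_1)\cdots w(x_s)$. Let $r_s(N)$ and $r_s^*(y,\tau)$ count the solutions of (1) and (2) with weight $w(x)$. Put
$$\mathfrak J_s(y)=\frac{\Gamma(1+1/c)^s}{\Gamma(s/c)}\,y^{s/c-1}.$$

**Theorem B.** *For almost every $c>1$, every integer $s>c$ and both weights,*
$$\sum_{N\le X}|r_s(N)-\mathfrak J_s(N)|=o(X^{s/c}). \tag{3}$$
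*Moreover, if $0\le\theta<s/c-1$, then uniformly for $X^{-\theta}\le\tau\le1$,*
$$\int_0^X\Big|\frac{r_s^*(y,\tau)}{2\tau}-\mathfrak J_s(y)\Big|\,dy=o(X^{s/c}). \tag{4}$$

For an asymptotic formula with no exceptional targets we obtain a subquadratic bound.

**Theorem C.** *Let $d\ge2$ be an integer and let $w=1$. For almost every $c\in(1,\frac32d^2)$, every $s>d^2(2d+1)$ and every fixed $\tau>0$,*
$$r_s(N)\sim\mathfrak J_s(N),\qquad r_s^*(y,\tau)\sim2\tau\,\mathfrak J_s(y).$$
*Thus $\frac{4\sqrt6}{9}c^{3/2}+O(c)$ summands suffice for almost every $c$.*

Unlike the earlier bounds, these theorems say nothing about any prescribed exponent, because the exceptional null set is not explicit. We also do not decide whether $G(c)=\lceil c\rceil$.

### Method

The key idea of Poulias [Po], building on [AZ], has three steps:

1. Replace $x^c$ on short intervals by a Taylor polynomial of high degree $n$.
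2. Apply the sharp mean value theorem for the moment curve.
3. Solve a spacing problem for the Taylor coefficients.

In that argument the moment $n(n+1)$ is the number of summands, which makes the bound quadratic.

We carry out the same three steps *in the variable $c$*. The moment $n(n+1)$ is then only a Hölder exponent and costs no summands. The number of summands matters only in the spacing problem, which requires merely that there be more tuples than targets.

In the second step we use decoupling [BDG] in place of Vinogradov's mean value theorem. The form we need, Lemma 1, is essentially the high-frequency estimate in the restricted projection theorem of Gan, Guo and Wang [GGW]. We include a short proof, using the iteration of Pramanik and Seeger [PrS]. Theorem C also uses a theorem of Zahl [Za].

**Notation.** We write $e(x)=e^{2\pi ix}$, $S_c(x)=\sum_i x_i^c$, and $|v|$ for the sup norm of a vector. A vector $v\in\mathbb R^{n+1}$ is identified with the polynomial $v(t)=v_0+\dots+v_nt^n$. The *spectrum* of a function is the support of its distributional Fourier transform.

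Fix an even real Schwartz function $\omega$ with $\hat\omega=1$ on $[-1,1]$ and $\hat\omega=0$ outside $[-2,2]$. Put $\omega_R(y)=R\omega(Ry)$. For a function $g$ of two variables, convolutions, spectra and Lipschitz constants refer to the second variable. Implied constants may depend on fixed data, but never on $g$ or on the scales $P,Q,R,\delta$.

## 2. A consequence of decoupling

We use the following form of the Bourgain–Demeter–Guth theorem [BDG]; see also [Dem, Chapter 12] and [GLYZ].

**Decoupling.** *Let $m\ge1$, $p\ge m(m+1)$ and $K\in\mathbb N$. For $0\le a<K$, let $f_a\in L^p(\mathbb R^m)$ have spectrum within distance $C_0K^{-m}$ of the arc $\{(t,\dots,t^m):a/K\le t\le(a+1)/K\}$. Then*
$$\Big\|\frac1K\sum_af_a\Big\|_p^p\le C(m,p,C_0,\varepsilon)\,K^{\varepsilon-m(m+1)/2}\,\frac1K\sum_a\|f_a\|_p^p. \tag{5}$$

This is $\ell^2$ decoupling in the range $p\ge m(m+1)$, followed by Hölder's inequality. By Fubini's theorem, (5) also holds in higher dimensions if, after an invertible linear change of variables, $m$ of the frequency coordinates satisfy the hypothesis.

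**Lemma 1.** *Let $n\ge1$, $p=n(n+1)$ and $R\ge1$. Let $g$ be measurable on $[0,1]\times\mathbb R$, with $|g|\le1$ and spectrum in $\{1\le|\lambda|\le4\}$. Put*
$$Tg(v)=\int_0^1g(t,v(t))\,dt .$$
*If $V\subset[-R,R]^{n+1}$ is a multiset with at most $M$ points in any unit cube, then*
$$\sum_{v\in V}|Tg(v)|^p\ll_{n,\varepsilon}MR^{1+\varepsilon}.$$

*Proof.* Let $K=K(n,\varepsilon)$ be a large integer. We may assume that $R=K^\ell$ with $\ell\in\mathbb N$. By a smooth partition of unity with $O(K^n)$ pieces, we may also assume that the spectrum of $g$ lies within $K^{-n}$ of a number $\lambda_0$ with $1\le|\lambda_0|\le4$.

Choose a Schwartz function $\chi$ with spectrum in the unit ball and $|\chi|\ge1$ on $[-1,1]^{n+1}$. For an interval $I\subset[0,1]$ put
$$F_I(v)=\frac{\chi(v/R)}{|I|}\int_Ig(t,v(t))\,dt .$$
Write $\gamma(t)=(1,t,\dots,t^n)$. The spectrum of $F_I$ lies within $1/R$ of
$$\{\lambda\gamma(t):t\in I,\ |\lambda-\lambda_0|\le K^{-n}\}.$$

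Let $1\le i\le\ell$, let $I=[t_0,t_0+\rho]$ with $\rho=K^{1-i}$, and put $m=m_i=\min(n,\lfloor\ell/i\rfloor)$. Consider the linear map that takes $\lambda_0\gamma(t)$ to $\gamma((t-t_0)/\rho)$ for all $t$. Its $j$th row has entries $O_n(\rho^{-j})$. So for $1\le j\le m$, the $j$th coordinate of a point of the transformed spectrum is
$$\Big(\frac{t-t_0}{\rho}\Big)^j+O_n(K^{-n}+\rho^{-m}R^{-1})=\Big(\frac{t-t_0}{\rho}\Big)^j+O_n(K^{-m}).$$
The function $F_I$ is the mean of the $F_{I'}$ over the $K$ equal subintervals $I'$ of $I$. Hence (5) gives
$$\|F_I\|_p^p\le CK^{\varepsilon-m_i(m_i+1)/2}\max_{I'}\|F_{I'}\|_p^p ,$$
with $C$ independent of $K$. Take $K$ so large that $C\le K^\varepsilon$, and iterate over $i$. We have
$$\sum_{i=1}^{\ell}\frac{m_i(m_i+1)}2=\sum_{j=1}^nj\lfloor\ell/j\rfloor\ge n\ell-n^2 .$$
Trivially $\|F_I\|_p^p\ll R^{n+1}$ for every $I$. Therefore $F=F_{[0,1]}$ satisfies $\|F\|_p^p\ll R^{1+2\varepsilon}$.

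Finally, $F$ has spectrum in a fixed ball, so $F=F*\chi_1$ for a fixed Schwartz function $\chi_1$. Thus $|F|^p\ll|F|^p*|\chi_1|$. Summing over $V$ gives $\sum_{v\in V}|F(v)|^p\ll M\|F\|_p^p$. ∎

## 3. Taylor expansion in the exponent

Fix $s\ge2$ and a compact interval $J\subset(1,s)$. Call a box $\mathcal B=\prod_{i\le s}(a_i,b_i]$ *separated* if the intervals $[a_i,b_i]$ are pairwise disjoint subsets of $(0,1]$. Fix such a box, and put
$$\mathcal B_P=\mathcal B\cap P^{-1}\mathbb Z^s,\qquad \phi_z(c)=z_1^c+\dots+z_s^c .$$

**Lemma 2.** *For $c\in J$ and $z,z'\in\mathcal B$,*
$$|z-z'|\ll\max_{0\le j<2s}|\phi_z^{(j)}(c)-\phi_{z'}^{(j)}(c)| .$$

*Proof.* Put $u_l=\log z_l$ and $u_l'=\log z_l'$. For a given $i$, the polynomial
$$\pi(u)=(u-u_i')\prod_{l\ne i}(u-u_l)(u-u_l')$$
has degree $2s-1$ and bounded coefficients. Applying $\pi(d/dc)$ to $\phi_z-\phi_{z'}$ gives $\pi(u_i)e^{cu_i}$. Since $\mathcal B$ is separated, this has modulus $\gg|z_i-z_i'|$. ∎

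The next proposition is the central estimate.

**Proposition 3.** *Let $1<b<s$. There is $\eta>0$ with the following property. If $g$ is measurable on $J\times\mathbb R$, bounded by $1$ and $P^b$-Lipschitz, and $1\le Q\le P$, then*
$$P^{-s}\sum_{z\in\mathcal B_P}\Big|\int_J(g-g*\omega_Q)(c,\phi_z(c))\,dc\Big|\ll Q^{-\eta}.$$

*Proof.* Put $b'=(b+s)/2$. Choose $R_1\asymp P^{b'}$ such that $R_1/Q$ is a power of two. Then
$$g-g*\omega_Q=(g-g*\omega_{R_1})+\sum_{R=2^iQ<R_1}g_R,\qquad g_R=g*(\omega_{2R}-\omega_R),$$
where $i\ge0$. The first term is $O(P^{b-b'})$, by the Lipschitz condition. Each $g_R$ is $O(1)$, is $O(R)$-Lipschitz, and has spectrum in $\{R\le|\lambda|\le4R\}$. It suffices to show that $g_R$ contributes $O(R^{-\eta})$.

Put $n=6s$ and $p=n(n+1)$. Divide $J$ into equal intervals $[c_0,c_0+\rho]$ with $\rho\asymp R^{-1/n}$. On one such interval, Taylor's theorem gives
$$R\phi_z(c_0+\rho t)=v_z(t)+O(\rho)\quad(0\le t\le1),\qquad v_z=\big(R\rho^j\phi_z^{(j)}(c_0)/j!\big)_{0\le j\le n}.$$
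Here $|v_z|\ll R$. With $\tilde g(t,y)=g_R(c_0+\rho t,y/R)$, we obtain
$$\frac1\rho\int_{c_0}^{c_0+\rho}g_R(c,\phi_z(c))\,dc=T\tilde g(v_z)+O(\rho).$$

If $|v_z-v_{z'}|\le1$, then Lemma 2 gives $|z-z'|\ll R^{-1}\rho^{-2s}\ll R^{-2/3}$. So a unit cube contains $v_z$ for at most $M\ll(1+PR^{-2/3})^s$ points $z\in\mathcal B_P$. Since $R\ll P^{b'}$ and $s\ge2$,
$$MP^{-s}\ll P^{-s}+R^{-2s/3}\ll R^{-1-\sigma},\qquad\sigma=\min(1/3,\ s/b'-1)>0 .$$
Hölder's inequality and Lemma 1 now give
$$P^{-s}\sum_{z\in\mathcal B_P}|T\tilde g(v_z)|\ll(MP^{-s}R^{1+\sigma/2})^{1/p}\ll R^{-\sigma/(2p)} .$$
Averaging over the subintervals of $J$ completes the proof. ∎

## 4. Fractional parts

For equation (1) we must also show that the fractional parts $\{x_i^c\}$ remain equidistributed when $S_c(x)$ is prescribed. For $h\in\mathbb Z^s$ write $h\cdot x^c=\sum_i h_ix_i^c$.

**Proposition 4.** *Fix $h\in\mathbb Z^s$ whose coordinates are not all equal. There is $\eta'>0$ with the following property. If $g$ is measurable on $J\times\mathbb R$, bounded by $1$, and each $g(c,\cdot)$ is $P^c$-Lipschitz, then*
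$$P^{-s}\sum_{z\in\mathcal B_P}\Big|\int_Jg(c,\phi_z(c))\,e(h\cdot(Pz)^c)\,dc\Big|\ll P^{-\eta'}. \tag{6}$$

*Proof.* We may assume that $h_1\ne h_2$ and that $P$ is large. Put $g(c,\cdot)=0$ for $c\notin J$. Fix $b\in(\max J,s)$ and take $\eta$ from Proposition 3. Let $L=P^\kappa$, where $\kappa=\min(1/10,\eta/(8s))$.

*Step 1: a short average in $c$.* For $0\le u\le L$ put $c_u=c+uP^{-c}$. Define
$$A(z)=\sum_iz_i^c\log z_i,\qquad B(z)=\sum_ih_iz_i^c\log(Pz_i),$$
suppressing the dependence on $c$. By Taylor's theorem,
$$\phi_z(c_u)=\phi_z(c)+uP^{-c}A(z)+O(L^2P^{-2c}),$$
$$h\cdot(Pz)^{c_u}=h\cdot(Pz)^c+uB(z)+O(L^2P^{-c}\log^2P).$$
The map $c\mapsto c_u$ moves points by $O(L/P)$ and has derivative $1+O(LP^{-1}\log P)$. So replacing $c$ by $c_u$ in the integrand of (6) changes the integral by $O(P^{-1/2})$. Averaging over $u$, we find that the left side of (6) is at most
$$P^{-s}\sum_{z\in\mathcal B_P}\int_J\Theta_z(c,\phi_z(c))\,dc+O(P^{-1/2}), \tag{7}$$
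where
$$\Theta_z(c,y)=\Big|\frac1L\int_0^Lg\big(c_u,\,y+uP^{-c}A(z)\big)\,e(uB(z))\,du\Big| .$$
This function is bounded by $1$ and is $O(P^c)$-Lipschitz in $y$. It is $O(L\log P)$-Lipschitz in $z$ on a neighbourhood of $\mathcal B$.

*Step 2: from the lattice to Lebesgue measure.* Let $Q=P^{1/2}$, and divide $\mathcal B$ into $O(L^{2s})$ boxes of diameter $O(L^{-2})$. On the box with centre $\zeta$, replace $\Theta_z$ by $\Theta_\zeta$. Then replace it by $\Theta_\zeta*\omega_Q$, using Proposition 3, and finally by $\Theta_z*\omega_Q$. The total error in (7) is
$$O(L^{-1}\log P+L^{2s}Q^{-\eta}).$$
The function $z\mapsto(\Theta_z*\omega_Q)(c,\phi_z(c))$ is $O(Q)$-Lipschitz. So the normalised sum over $z$ may be replaced by an integral, with error $O(Q/P)$. By the Cauchy–Schwarz inequality, it now suffices to prove that
$$\int_{\mathcal B}\Theta_z(c,\phi_z(c)-y_0)^2\,dz\ll L^{-1/2} \tag{8}$$
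uniformly for $c\in J$ and $y_0\in\mathbb R$.

*Step 3: proof of (8).* Fix $z_3,\dots,z_s$. Put $\xi_1=z_1^c$, $\xi_2=z_2^c$ and $y=\phi_z(c)$. The change of variables $(z_1,z_2)\mapsto(\xi_1,y)$ has Jacobian $\asymp1$.

Cover the range of $y$ by $O(1/\ell)$ intervals $Y$ of length $\ell=LP^{-c}$. On each $Y$, replace $y$ by the left endpoint of $Y$ in the arguments of $A$ and $B$. This changes $\Theta_z$ by $O(\ell L\log P)=O(P^{-1/2})$. Now $A$ and $B$ are functions of $\xi_1$ on an interval, along which $\xi_1+\xi_2$ is constant and $|\xi_1-\xi_2|\asymp1$. We have
$$c\,\frac{dA}{d\xi_1}=\log\frac{\xi_1}{\xi_2},\qquad c\,\frac{d^2A}{d\xi_1^2}=\frac1{\xi_1}+\frac1{\xi_2},$$
and both have modulus $\asymp1$. So we may use $a=A$ as a variable, and $|d^2\xi_1/da^2|\asymp1$. Also, $B-(h_1-h_2)\xi_1\log P$ has bounded first and second derivatives. Hence
$$|d^2B/da^2|\asymp\log P .$$

Let $g_u(y)=g(c_u,y-y_0)$ on a sufficiently large $O(\ell)$-neighbourhood of $Y$, and $g_u(y)=0$ elsewhere. Then $\|g_u\|_2^2\ll\ell$. By Plancherel's theorem, the contribution of $Y$ is at most a constant times
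$$\iint\Big|\frac1L\int_0^Lg_u(y+uP^{-c}a)\,e(uB)\,du\Big|^2dy\,da
=\frac1{L^2}\int_0^L\!\!\int_0^L\!\!\int\hat g_u(\lambda)\overline{\hat g_{u'}(\lambda)}\,E(u-u',\lambda)\,d\lambda\,du\,du',$$
where
$$E(v,\lambda)=\int e\big(v(\lambda P^{-c}a+B)\big)\,da .$$
Van der Corput's second-derivative lemma gives $E(v,\lambda)\ll|v|^{-1/2}$, uniformly in $\lambda$. So $Y$ contributes $O(\ell L^{-1/2})$. Summing over $Y$ and integrating over $z_3,\dots,z_s$ proves (8). ∎

## 5. Proofs of Theorems A and B

**Proposition 5.** *Let $s\ge2$. For almost every $c\in(1,s)$ and both weights, the following hold as $P\to\infty$ through powers of two.*

*(i) If $0\le\theta<s-c$, then uniformly for $P^\theta$-Lipschitz $g:\mathbb R\to\mathbb C$ with $|g|\le1$,*
$$\sum_{x\in[1,P]^s}w(x)g(S_c(x))=\int_{[0,P]^s}g(S_c(x))\,dx+o(P^s).$$

*(ii) If the coordinates of $h\in\mathbb Z^s$ are not all equal, then uniformly for $1$-Lipschitz $g$ with $|g|\le1$,*
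$$\sum_{x\in[1,P]^s}w(x)g(S_c(x))\,e(h\cdot x^c)=o(P^s).$$

*Proof.* Divide $(0,1]^s$ into $D^s$ equal cubes. Those that are not separated have total volume $O(1/D)$. By the prime number theorem, their dilates by $P$ carry weight $(O(1/D)+o(1))P^s$. Since $D$ is arbitrary, it suffices to prove both statements with $x$ restricted to $P\mathcal B$, where $\mathcal B$ is a separated box with rational vertices.

A countable union of null sets is null. We may therefore fix $\mathcal B$, $J$, $w$, $h$ and a rational number $b\in(1,s)$. In (i), the rescaled function $y\mapsto g(P^cy)$ is $P^b$-Lipschitz once $b\ge c+\theta$.

Put $Q=\exp((\log P)^{1/3})$ and
$$D_P(c)=\sup_g\Big|P^{-s}\sum_{z\in\mathcal B_P}w(Pz)\,(g-g*\omega_Q)(\phi_z(c))\Big|,$$
where $g$ runs over the $P^b$-Lipschitz functions bounded by $1$. The supremum may be taken over a countable family that is dense for locally uniform convergence. So we can choose $g(c,\cdot)$ measurably in $c$, in such a way that the expression inside the modulus is real and at least $D_P(c)/2$. Proposition 3 then gives
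$$\int_JD_P(c)\,dc\ll(\log P)^sQ^{-\eta}.$$
This is summable over powers of two. Hence $D_P(c)\to0$ for almost every $c\in J$. The same argument, with Proposition 4 in place of Proposition 3, proves (ii).

To finish (i), note that $g*\omega_Q$ is bounded and $O(Q)$-Lipschitz. Divide $\mathcal B$ into boxes of side $\asymp Q^{-2}$. The prime number theorem with its classical error term, or direct counting if $w=1$, gives
$$P^{-s}\sum_{z\in\mathcal B_P}w(Pz)(g*\omega_Q)(\phi_z(c))=\int_{\mathcal B}(g*\omega_Q)(\phi_z(c))\,dz+o(1).$$
The image of Lebesgue measure on $\mathcal B$ under $z\mapsto\phi_z(c)$ has a density $\nu\in L^1(\mathbb R)$. Replacing $g*\omega_Q$ by $g$ in the last integral costs at most $\|\nu*\omega_Q-\nu\|_1=o(1)$. All these estimates are uniform in $g$. ∎

**Proof of Theorem B.** Fix $c$ such that Proposition 5 holds for every $s>c$. Given $X$, choose a power of two $P$ with $2X\le P^c\ll X$. If $g$ vanishes on $(P^c,\infty)$, the restrictions $x_i\le P$ are redundant, and Dirichlet's integral gives
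$$\int_{[0,P]^s}g(S_c(x))\,dx=\int_0^\infty g(y)\mathfrak J_s(y)\,dy. \tag{9}$$

To prove (4), let $\sigma(y)$ be the sign of $r_s^*(y,\tau)/(2\tau)-\mathfrak J_s(y)$ on $[0,X]$, and $0$ elsewhere. Put
$$g(y)=\frac1{2\tau}\int_{y-\tau}^{y+\tau}\sigma(y')\,dy' .$$
This function is bounded by $1$ and is $P^{c\theta}$-Lipschitz, and $c\theta<s-c$. By Proposition 5(i) and (9),
$$\int\sigma(y)\frac{r_s^*(y,\tau)}{2\tau}\,dy=\sum_xw(x)g(S_c(x))=\int_0^\infty g\,\mathfrak J_s+o(X^{s/c})=\int_0^X\sigma\,\mathfrak J_s+o(X^{s/c}).$$
This is (4).

To prove (3), for a compactly supported function $F$ on $\mathbb R\times(\mathbb R/\mathbb Z)^{s-1}$ put
$$r_F(N)=\sum_{x\in\mathbb N^s}w(x)\,F\big(S_c(x)-N;\ x_1^c,\dots,x_{s-1}^c\big).$$
Let $\Phi(y;\vartheta)$ be the indicator function of the condition $0\le y-\sum_{i<s}\{\vartheta_i\}<1$. Then $\int\Phi=1$. Since
$$S_c(x)-N-\sum_{i<s}\{x_i^c\}=\sum_{i\le s}\lfloor x_i^c\rfloor-N+\{x_s^c\},$$
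we have $r_\Phi(N)=r_s(N)$.

Let $\mathcal F$ be the linear span of the functions $\psi(y)e(h\cdot\vartheta)$, with $\psi\in C_c^\infty(\mathbb R)$ and $h\in\mathbb Z^{s-1}$. We claim that
$$\sum_{N\le X}\Big|r_F(N)-\mathfrak J_s(N)\int F\Big|=o(X^{s/c})\qquad(F\in\mathcal F). \tag{10}$$
It suffices to treat $F=\psi(y)e(h\cdot\vartheta)$. For any unimodular numbers $\sigma_N$, the function $g(y)=\sum_{N\le X}\sigma_N\psi(y-N)$ is $O(1)$ and $O(1)$-Lipschitz, and
$$\sum_{N\le X}\sigma_Nr_F(N)=\sum_xw(x)g(S_c(x))\,e\big((h,0)\cdot x^c\big).$$
If $h\ne0$, this is $o(X^{s/c})$ by Proposition 5(ii). If $h=0$, then by Proposition 5(i) and (9) it equals
$$\sum_{N\le X}\sigma_N\mathfrak J_s(N)\int\psi+o(X^{s/c}).$$
Both estimates are uniform in the $\sigma_N$, so (10) follows.

For each $\varepsilon>0$ there are real $F_\pm\in\mathcal F$ with
$$F_-\le\Phi\le F_+,\qquad\int(F_+-F_-)<\varepsilon. \tag{11}$$
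Indeed, $\Phi$ is Riemann integrable, so it can be sandwiched between smooth compactly supported functions. Truncate their Fourier series in $\vartheta$, and absorb the uniformly small error in a small multiple of a bump function of $y$. Since $r_{F_-}\le r_s\le r_{F_+}$, estimate (3) follows from (10) on letting $\varepsilon\to0$. ∎

**Proof of Theorem A.** The lower bounds were noted in the introduction. Let $c$ be a non-integer satisfying Theorem B, and put $s=\lceil c\rceil$.

Let $E$ be the set of $N\le X$ with $r_s(N)=0$. Since $\mathfrak J_s$ is increasing, (3) gives
$$|E|^{s/c}\ll\sum_{N\in E}\mathfrak J_s(N)=o(X^{s/c}).$$
So $|E|=o(X)$, and $G_1(c)\le s$. For every large $N$, there is then an $n<N$ such that both $n$ and $N-n$ are represented. Hence $G(c)\le2s$.

This argument applies to both weights. Using (4) and Lebesgue measure in the same way gives $H_1(c)\le s$. Applying this with $\tau/2$ in place of $\tau$ gives $H(c)\le2s$. ∎

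## 6. Proof of Theorem C

Fix $d\ge2$, and put
$$k=2d,\qquad\ell=\tfrac12k(k+1),\qquad\beta=\tfrac32d,\qquad T=\beta d,\qquad u=\ell d=d^2(2d+1).$$
In this section $J\subset(1,T)$ is a compact interval containing no integer, and $P$ is a power of two. Let $z,z'$ be independent and uniformly distributed on $(1,2]^\ell\cap P^{-1}\mathbb Z^\ell$, and put $\phi_z(c)=\sum_{i\le\ell}z_i^c$.

We again expand in the exponent, but now only to degree $d-1$. This requires a stronger spacing estimate.

**Lemma 6.** *For $1\le m\le d$, $c\in J$ and any $\delta_0,\dots,\delta_{m-1}>0$,*
$$\Pr\big(|\phi_z^{(j)}(c)-\phi_{z'}^{(j)}(c)|\le\delta_j\ \text{ for }0\le j<m\big)\ll P^{m(m-1)/2+\varepsilon}\prod_{j<m}\max(\delta_j,P^{-k}).$$

*Proof.* Consider the curve
$$\gamma(x)=(x,\dots,x^{k-m},\ x^c,\ x^c\log x,\dots,x^c\log^{m-1}x)\qquad(1\le x\le2).$$
Together with the constant $1$, its coordinates form a fundamental system for an Euler differential equation of order $k+1$. So their Wronskian, which is $\det(\gamma',\dots,\gamma^{(k)})$, does not vanish.

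Decoupling holds uniformly for this compact family of nondegenerate curves [GLYZ, Lemma 3.6]. Put $Z=\sum_i\gamma(z_i)$ and $Z'=\sum_i\gamma(z_i')$. The standard discrete consequence of decoupling [BDG, §4] is
$$\Pr(|Z-Z'|\le P^{-k})\ll P^{-\ell+\varepsilon}.$$
Tile $\mathbb R^k$ by cubes $\mathcal Q$ of side $P^{-k}$. Then $\sum_{\mathcal Q}\Pr(Z\in\mathcal Q)^2\ll P^{-\ell+\varepsilon}$. By the Cauchy–Schwarz inequality, $Z-Z'$ lies in any given cube of side $P^{-k}$ with probability $O(P^{-\ell+\varepsilon})$.

For $i\le k-m$, the $i$th coordinate of $Z-Z'$ takes $O(P^i)$ values. So the event in the lemma is covered by
$$O\Big(P^{(k-m)(k-m+1)/2}\prod_{j<m}P^k\max(\delta_j,P^{-k})\Big)$$
such cubes. It remains to note that $(k-m)(k-m+1)/2+mk-\ell=m(m-1)/2$. ∎

Put $q=d/(d-1)$, and let $0<\delta\le1/2$. We use the main theorem of [Za, §1.4] for polynomials of degree less than $d$.

**Zahl's theorem.** *Let $V$ be a $\delta$-separated subset of a fixed bounded set in $\mathbb R^d$, with $O(r/\delta)$ points in each ball of radius $r\ge\delta$. Then for fixed $C$,*
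$$\int_0^1\!\!\int_{\mathbb R}\big(\#\{v\in V:|v(t)-y|\le C\delta\}\big)^q\,dy\,dt\ll\delta^{1-\varepsilon}\,\#V .$$

Zahl states this with the constants equal to $1$. The version above follows by applying his statement at a smaller constant multiple of $\delta$ and taking $O(1)$ vertical translates.

For a measure $\mu$ on $\mathbb R^d$ put
$$D_\mu(t,y)=\delta^{-1}\mu\{v:|v(t)-y|\le C\delta\}\qquad(0\le t\le1,\ y\in\mathbb R).$$

**Lemma 7.** *Let $\mu$ be a probability measure on a fixed bounded subset of $\mathbb R^d$. Suppose that $E\ge1$ and $(\mu\times\mu)\{|v-v'|\le r\}\le Er$ for all $r\ge\delta$. Then $\|D_\mu\|_q^q\ll\delta^{-\varepsilon}E$.*

*Proof.* First let $\nu$ be a measure on the bounded set that gives mass at most $r$ to each cube of side $r\ge\delta$. Order the $\delta$-cubes of a dyadic grid so that each larger dyadic cube is a consecutive block. Assign to these cubes $\mathcal Q$ consecutive half-open intervals of lengths $\nu(\mathcal Q)/\delta\le1$.

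Select $\mathcal Q$ if its interval meets $U+\mathbb Z$, where $U$ is uniform on $[0,1]$. Each cube is selected with probability $\nu(\mathcal Q)/\delta$. A dyadic cube of side $r$ contains at most $r/\delta$ selected cubes. Apply Zahl's theorem to the selected centres, with a larger $C$. Jensen's inequality gives
$$\|D_\nu\|_q^q\ll\delta^{-\varepsilon}\nu(\mathbb R^d). \tag{12}$$

Now let $\Lambda(v)$ be the supremum of $\mu(B(v,r))/r$ over $r=2^i\delta$ with $i\ge0$. On the support of $\mu$ we have $1\ll\Lambda\le1/\delta$. The hypothesis gives $\int\Lambda\,d\mu\ll E\log(1/\delta)$.

For dyadic $\lambda$, let $\mu_\lambda$ be the restriction of $\mu$ to $\{\lambda\le\Lambda<2\lambda\}$. Then (12) applies to $\mu_\lambda/(4\lambda)$. Since $q\le2$,
$$\|D_{\mu_\lambda}\|_q^q\ll\delta^{-\varepsilon}\lambda^{q-1}\mu_\lambda(\mathbb R^d)\ll\delta^{-\varepsilon}\int\Lambda\,d\mu .$$
Sum over the $O(\log(1/\delta))$ values of $\lambda$. ∎

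**Proposition 8.** *For almost every $c\in(1,T)$, every $\varepsilon>0$ and all powers of two $P$,*
$$\int_{|\alpha|\le P^{T-c}}\Big|\sum_{P<x\le2P}e(\alpha x^c)\Big|^u\,d\alpha\ll_{c,\varepsilon}P^{u-c+\varepsilon}.$$

*Proof.* Put $\delta=P^{-T}$. Divide $J$ into equal intervals $[c_0,c_0+\rho]$ with $\rho\asymp P^{-\beta}$. On each of them,
$$\phi_z(c_0+\rho t)=v_z(t)+O(\delta),\qquad v_z=\big(\rho^j\phi_z^{(j)}(c_0)/j!\big)_{0\le j<d}.$$

We check the hypothesis of Lemma 7 for the law of $v_z$. The case $r\ge1$ is trivial, so let $r=P^{-a}$ with $0\le a\le T$. Let $m\ge1$ be least with $a-(m-1)\beta\le k$. Then $m\le d$, so $\beta+m/2\le k$. Lemma 6 with $\delta_j\asymp P^{j\beta-a}$ gives
$$\Pr(|v_z-v_{z'}|\le r)\ll P^{m(m-1)/2+\varepsilon}\,P^{-k(m-1)}\,P^{(m-1)\beta-a}=rP^{\varepsilon-(m-1)(k-\beta-m/2)}\le rP^\varepsilon .$$

Put $\Delta_c(y)=\delta^{-1}\Pr(|\phi_z(c)-y|\le\delta/4)$. Applying Lemma 7 on each subinterval gives
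$$\int_J\|\Delta_c\|_q^q\,dc\ll P^\varepsilon .$$
By Markov's inequality and the Borel–Cantelli lemma, $\|\Delta_c\|_q\ll_{c,\varepsilon}P^\varepsilon$ for almost every $c\in J$.

The exponent conjugate to $q$ is $d$. The Fourier transform of $\delta^{-1}1_{[-\delta/4,\delta/4]}$ is $\gg1$ on $[-1/\delta,1/\delta]$. So the Hausdorff–Young inequality gives
$$\int_{|\xi|\le P^T}\Big|\frac1P\sum_{P<x\le2P}e\big(\xi(x/P)^c\big)\Big|^{\ell d}\,d\xi\ll\|\hat\Delta_c\|_d^d\le\|\Delta_c\|_q^d\ll P^\varepsilon .$$
Substitute $\xi=\alpha P^c$, and cover $(1,T)\setminus\mathbb Z$ by countably many intervals $J$. ∎

**Proof of Theorem C.** Fix a non-integer $c$ satisfying Proposition 8, and let $s>u$. Given a large real $N$, choose a power of two $P$ with $2N\le P^c\ll N$. Put $f(\alpha)=\sum_{x\le P}e(\alpha x^c)$.

For a sufficiently small $\kappa\in(0,1)$,
$$\int_{|\alpha|\le P^\kappa}|f(\alpha)|^u\,d\alpha\ll P^{u-c+\varepsilon}. \tag{13}$$
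To see this, apply Proposition 8 to the dyadic blocks of length at least $P^{\kappa/(T-c)}$, and estimate the shorter blocks trivially.

There is also $\eta>0$ such that
$$f(\alpha)\ll P^{1-\eta}\qquad(P^{1/4-c}\le|\alpha|\le P). \tag{14}$$
This follows from van der Corput's derivative test ([GK, Theorem 2.9], quoted as [Po, Lemma 4.1]). For $c\notin\mathbb Z$, $j\ge2$ and $W=|\alpha|Y^c$, the test states that
$$\sum_{Y<x\le2Y}e(\alpha x^c)\ll Y(WY^{-j})^{1/(2^j-2)}+Y/W .$$
Use it with $j>2(c+1)$ for $Y\ge P^{1-1/(8c)}$, and treat smaller $Y$ trivially.

Let $F=\psi(y)e(h\cdot\vartheta)\in\mathcal F$, and put $h_s=0$. By Fourier inversion,
$$r_F(N)=\int\hat\psi(\alpha)e(-\alpha N)\prod_{i=1}^sf(\alpha+h_i)\,d\alpha .$$
The range $|\alpha|>P^\kappa/2$ is negligible, because $\hat\psi$ decays rapidly. In the remaining range, consider the set where $|\alpha+h_i|\ge P^{1/4-c}$ for some $i$. Apply (14) to that factor. Apply Hölder's inequality and (13) to the other $s-1\ge u$ factors. This set contributes $O(P^{s-c-\eta+\varepsilon})$. If $h\ne0$, nothing else remains.

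If $h=0$, there remains the interval $|\alpha|<P^{1/4-c}$. On it, partial summation gives $f(\alpha)=I(\alpha)+O(P^{1/4})$, where
$$I(\alpha)=\int_0^Pe(\alpha x^c)\,dx\ll\min(P,|\alpha|^{-1/c}).$$
Replacing $f$ by $I$ and extending the integral to $\mathbb R$ costs $o(P^{s-c})$. By (9), the resulting integral is
$$\int_{[0,P]^s}\psi(S_c(x)-N)\,dx=\Big(\int\psi+o(1)\Big)\mathfrak J_s(N).$$

Thus $r_F(N)=(\int F+o(1))\,\mathfrak J_s(N)$ for every $F\in\mathcal F$. The sandwich (11) gives $r_s(N)\sim\mathfrak J_s(N)$ for integers $N$. Sandwiching $1_{(-\tau,\tau)}(y)$ instead gives the formula for $r_s^*$. The last assertion of the theorem follows on taking $d=\max(2,\lceil\sqrt{2c/3}\,\rceil)$. ∎
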